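\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{question}{Question}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\id}{\mathrm{id}}

\title{Simply connected 6--manifolds as\\ 3--fold branched covers of the 6--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of sheets needed to represent all the closed simply connected 6--manifolds as branched covers of $S^6$: it is three. In particular, the cup length bound of Berstein and Edmonds is attained by $\CP^3$ and by every closed simply connected symplectic 6--manifold. Surgeries on the branching set reduce the problem to $S^2\times\CP^2$ and $\CP^3$. The first case follows from the Kuiper--Massey double covering, and the second from a family of degenerating rational curves parametrized by a lens space. In general the branching set cannot be made non-singular. The corresponding question for simply connected 4--manifolds is not decided here.
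\end{abstract}

\textbf{AMS Classification numbers}\quad Primary: 57M12. Secondary: 57R65.

\textbf{Keywords}\quad 6--manifolds, branched coverings, minimal degree, surgery

\section{Introduction}

By a theorem of Alexander \cite{A}, every closed orientable PL $m$--manifold is a branched cover of $S^m$. The number of sheets in his construction grows with the size of a triangulation, and this leaves the problem of how many sheets are actually required.

Here, a \emph{branched covering} of degree $d$ is a non-degenerate PL map $p\colon M\to N$ which is an ordinary $d$--fold covering outside a subpolyhedron of $N$ of codimension two. The smallest such subpolyhedron is the \emph{branching set} $B_p$. The covering is \emph{simple} when each meridian of $B_p$ permutes the sheets by a transposition, which we use as a label for the corresponding part of $B_p$.

The main lower bound is due to Berstein and Edmonds \cite[Theorem 2.5]{BE}: if $M$ has $k$ rational cohomology classes of positive degree with non-zero product, then every branched covering $M\to S^m$ has at least $k$ sheets. Thus, the torus $T^m$ requires $m$ sheets and $\CP^k$ requires $k$.

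In dimensions up to four, no manifold is worse than the torus. This is elementary for surfaces. It was proved by Hilden \cite{Hi}, Hirsch \cite{Hr} and Montesinos \cite{M74} for $m=3$, and by Piergallini \cite{P} for $m=4$. In the last case Iori and Piergallini \cite{IP} made the branching set non-singular at the price of a fifth sheet.

Simply connected manifolds should need fewer sheets. For example, $\CP^2$ is a double cover of $S^4$, by a theorem of Kuiper \cite{K} and Massey \cite{Ma}. Moreover, a closed 4--manifold without 1--handles is a 3--fold cover of $S^4$ (see Montesinos \cite{M78} and Blair, Cahn, Kjuchukova and Meier \cite{BCKM}), and it is asked in \cite{BCKM} whether simple connectivity is enough.

Six is the first dimension in which a simply connected manifold can have a non-zero triple product. We know of no published upper bound for the degree which holds for all such manifolds, nor of a 3--fold covering $\CP^3\to S^6$. We will see that three sheets always suffice. In Section 2 we lift surgeries along 2--spheres to coverings, in Section 3 we deal with $S^2\times\CP^2$ and $\CP^3$, and in Section 4 we obtain all the other manifolds from these two. The outcome is the following.

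\begin{theorem}
Every closed simply connected PL $6$--manifold is a simple $3$--fold branched cover of $S^6$.
\end{theorem}

\section{Surgery along membranes}

In dimension six there is no difference between PL and smooth manifolds, and we pass freely from one category to the other. All the 6--manifolds are oriented. In a simply connected one, an embedded 2--sphere is determined up to isotopy by its homology class. Its normal bundle is trivial if and only if $w_2$ vanishes on it, and then the oriented framing is unique, since $\pi_2(SO(4))=0$. So, we may speak of surgery on any class in $H_2$ on which $w_2$ vanishes. The result is simply connected, and its $H_2$ is the quotient by that class.

Let $p\colon M\to N$ be a simple 3--fold covering between closed 6--manifolds, with $M$ simply connected. The points where $B_p$ is locally flat form a 4--manifold, the \emph{regular part} of $B_p$. A \emph{membrane} attached to a component $R$ of the regular part is an embedded 2--disk $\Delta\subset N$ with $\Delta\cap B_p=\partial\Delta\subset R$. Two of the three lifts of $\Delta$ have a common boundary, hence they form a 2--sphere $S_\Delta\subset M$.

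The classes of these spheres, for a fixed $R$, form a subgroup of $H_2(M)$. Indeed, two membranes $\Delta$ and $\Delta'$ can be made disjoint by general position, and then joined by a half tube running along an arc in $R$. The sphere over the new membrane is a connected sum of $S_\Delta$ and $S_{\Delta'}$. Both relative orientations occur, because the half tube can be given a half twist along $R$.

We call $p$ \emph{full} if this subgroup is the whole of $H_2(M)$ for some $R$. Let $\F$ be the class of the closed simply connected 6--manifolds admitting a full simple 3--fold covering onto $S^6$. We claim that \emph{$\F$ is closed under reversal of orientation, connected sum and surgery on 2--spheres}. The first assertion is obvious.

For the second one, notice that the monodromy group of $p$ is the whole symmetric group. Therefore, there is an arc meeting $B_p$ only at its ends, both in $R$, along which the two ends have different labels. Over a regular neighborhood of this arc, $p$ is the product of $\id_{B^4}$ with the simple 3--fold covering $B^2\to B^2$ having two branching points. Given two full coverings of $S^6$, we remove such a ball from each base, together with the ball over it, and we glue along the boundaries. This gives a covering of $S^6$ by the connected sum. The two distinguished components are joined into one, and the balls can be chosen disjoint from membranes representing generators of $H_2$. So, the new covering is full.

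For the third assertion we use surgery along a symmetric sphere, as in \cite{M78} and \cite{HM}. Represent the given class by $S_\Delta$. The normal bundle of $\Delta$ is $\Delta\times\R^4$. Along $\partial\Delta$ it splits into the normal bundle of $\partial\Delta$ in $R$ and a line field $\lambda$. The local model $z\mapsto z^2$ shows that the normal bundle of $S_\Delta$ consists of two copies of $\Delta\times\R^4$, glued by the reflections which reverse $\lambda$. This loop of reflections is null-homotopic in $O(4)$ exactly when $\lambda$ is orientable. As $w_2$ vanishes on $S_\Delta$, the field $\lambda$ has a unit section, which extends over $\Delta$ because $\pi_1(S^3)=0$.

Hence, a ball $U$ around $\Delta$ has coordinates in $\R^2\times\R\times\R^3$ such that $\Delta=B^2\times0\times0$ and $B_p$ is given by $S^1\times0\times\R^3$. Over $U$ the covering consists of a double covering and a separate sheet. We replace the portion $S^1\times0\times B^3$ of $B_p$ by $B^2\times0\times S^2$, with the same label. Neither the base nor the separate sheet changes. The double cover of $U$ changes from $S^2\times B^4$ to $B^3\times S^3$, the deck transformation being in both cases a reflection in each factor. This is the surgery on $S_\Delta$. The component $R$ stays connected, and membranes for generators of $H_2(M)$ can be kept outside $U$. Thus the new covering is full, and the claim is proved.

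\section{Construction of two basic coverings}

We first show that \emph{$S^2\times\CP^2$ belongs to $\F$}. The method comes from \cite{IP}: an extra trivial sheet is added, and a surgery on the base is arranged so that its lift cancels the unwanted topology of the covering space.

The quotient by complex conjugation is a double covering $\CP^2\to S^4$ branched over $\RP^2$ (see \cite{K}, \cite{Ma}). Its product with $\id_{S^2}$ is a covering of $N=S^2\times S^4$ branched over $R=S^2\times\RP^2$, which we label by $(1\,2)$. By adding a small unknotted 4--sphere labelled by $(2\,3)$, we obtain a 3--fold covering
\[
(S^2\times\CP^2)\mathbin{\#}N\longrightarrow N .
\]
Take a sphere $\Sigma=S^2\times\{\mathrm{pt}\}$ disjoint from the branching set, with lifts $\Sigma_1,\Sigma_2,\Sigma_3$. Push a finger of $\Sigma$ through $R$ and another one through the 4--sphere. We keep the 4--sphere and both fingers over a small disk of the factor $S^2$. The resulting sphere $\Sigma'$ meets the branching set at the ends of two disjoint arcs $\alpha_1,\alpha_2\subset\Sigma'$, with labels $(1\,2)$ and $(2\,3)$ respectively. Each $\alpha_i$ cobounds a Whitney disk $\Omega_i$ with an arc of the branching set. The counterimage of $\Sigma'$ is a single sphere $\widetilde\Sigma=\Sigma_1\#\Sigma_2\#\Sigma_3$.

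Over a tubular neighborhood $\Sigma'\times B^4$ the covering is a product. Moreover, $\widetilde\Sigma\to\Sigma'$ extends to a covering $B^3\to B^3$, branched over the arcs $\alpha_1$ and $\alpha_2$ pushed into the interior. Then, we can replace $\Sigma'\times B^4$ and $\widetilde\Sigma\times B^4$ by copies of $B^3\times S^3$, and still have a simple 3--fold covering. The new base is $S^6$, since $\Sigma'$ is isotopic to $\Sigma$. Upstairs, a sphere $\{\mathrm{pt}\}\times S^4$ of the third sheet meets $\widetilde\Sigma$ transversally in one point. Surgeries on two such dual spheres have the same result, so the new covering space is $S^2\times\CP^2$.

It remains to find membranes attached to the component coming from $R$. The quotient of a conjugation invariant line of $\CP^2$ gives one of them, representing the class of the line. Another one is the union of $\Omega_1$ with the half disk swept out by $\alpha_1$ in a slice $B^3\times\{\mathrm{pt}\}$. The circle over $\alpha_1$ cuts off from $\widetilde\Sigma$ a disk $D$, which is the part lying in the first sheet. The disk over the half disk is homotopic to $D$ relative to the boundary, and the union of $D$ with the disk over $\Omega_1$ is homotopic to $\Sigma_1$, as we see by undoing the finger move. So, the second membrane represents the class of the factor $S^2$, and the covering is full.

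\medskip

Now we show that \emph{$\CP^3$ belongs to $\F$}. We regard $\CP^3$ as the $S^2$--bundle over $S^4$ whose clutching map generates $\pi_3(SO(3))$, that is, lifts to a map $S^3\to SU(2)$ of degree $\pm1$.

Identify $X=\CP^1$ with the boundary of the round ball $B^3$. Let $X'$ and $X''$ be copies of $X$, and put $q(z_0,z_1)=(z_0^2,z_1^2)$. By a \emph{family} over a compact polyhedron $K$ we mean a bundle $E\to K$ with fiber $S^2\times[0,1]$ and fiberwise boundary $K\times(X'\sqcup X'')$, together with a fiber preserving map $E\to K\times B^3$. On each fiber this map must be a 3--fold branched covering of $B^3$, equal to $q$ on $X'$ and to the identity on $X''$.

By the Smale conjecture \cite[Appendix]{H}, the homeomorphisms of $S^2\times[0,1]$ which fix one end pointwise form a contractible group. Hence, the trivialization of $K\times X'$ extends to $E$, uniquely up to homotopy. It identifies $X'$ with $X''$ by a homeomorphism depending on the point of $K$. This defines the \emph{clutching map} $K\to\mathrm{Homeo}(S^2)\simeq O(3)$ of the family.

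Every family over $S^3$ can be closed up, by means of $\id\times q$ and of the identity, to a 3--fold branched covering
\begin{equation}\label{closed}
(B^4\times X')\cup E\cup(B^4\times X'')\longrightarrow (B^4\times X)\cup(S^3\times B^3)=S^6 .
\end{equation}
The covering space is the $S^2$--bundle over $S^4$ with the same clutching map. All our families and their local trivializations will be semialgebraic. So, \eqref{closed} will be a finite semialgebraic map, which can be triangulated, and its domain will be a PL manifold by the uniqueness of semialgebraic triangulations \cite{SY}. As $H^3(\CP^3;\Z_2)=0$, the PL structure of $\CP^3$ is unique.

We begin with a family over the lens space $Y=S^3/\Z_3$, where the cubic roots of unity act on $S^3\subset\C^2$ as scalars. Write $[u,z]=u_0z_1-u_1z_0$ and $\langle z,u\rangle=z_0\bar u_0+z_1\bar u_1$. For $u\in S^3$, consider the curve $C_{u,t}\subset X\times X$ of bidegree $(3,1)$ with equation
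\begin{equation}\label{curve}
[u,z]\,[q(z),\zeta]=t\,\langle z,u\rangle^3\,\langle\zeta,q(u)\rangle .
\end{equation}
Multiplying $u$ by $e^{i\tau}$ has the same effect as multiplying $t$ by $e^{-6i\tau}$. In particular, the curve depends only on $t$ and on the class of $u$ in $Y$.

The curve $C_{u,0}$ is the union of the graph of $q$, which we identify with $X'$ through $z$, and of the line $z=u$, which we identify with $X''$ through $\zeta$. They meet at the point $(u,v)$, where $v=q(u)/|q(u)|$. Put $u^\perp=(-\bar u_1,\bar u_0)$, and near this point write
\[
z=u+a\,u^\perp,\qquad \zeta=v+b\,v^\perp,\qquad c=[q(z),\zeta]/|q(u)| .
\]
We have $c=b$ when $a=0$. Thus $(a,c)$ are local coordinates, in which \eqref{curve} becomes $ac=t$. By compactness, there is $\varepsilon>0$ such that $C_{u,t}$ is a smooth rational curve for every $u$ and $0<t\le\varepsilon$.

Let $E_u$ be the union of the collars $(X'\sqcup X'')\times[-1,0]$, of the curves $C_{u,t}\times\{t\}$ with $0\le t\le\varepsilon$, and of the cone over $C_{u,\varepsilon}$. Think of $B^3$ as the union of the concentric spheres $X\times\{t\}$, with $-1\le t\le\varepsilon$, and of the cone over the innermost one $X\times\{\varepsilon\}$. Then, the coordinate $\zeta$ defines a 3--fold branched covering $E_u\to B^3$.

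The local equation $ac=t$ shows that crossing the level $t=0$ attaches a 1--handle to the two collars, at $u\in X'$ and $v\in X''$, in such a way that the direction of $a$ is matched with that of $b=\bar a$. The cone then fills the remaining sphere. Now consider the orientation reversing isometry
\[
g_u\colon X'\to X'',\qquad u+a\,u^\perp\longmapsto v+\bar a\,v^\perp .
\]
Its mapping cylinder has exactly the same decomposition, continuously in $u$: the 1--handle is a neighborhood of the segment over $u$, and the rest is a disk times an interval. Therefore, the $E_u$'s form a family over $Y$ with clutching map $g_u$.

Let $A_u\in SU(2)$ be the matrix with columns $u$ and $u^\perp$, and let $\kappa$ denote complex conjugation. Then
\[
g_u=A_v\,\kappa\,A_u^{-1}=h(u)\,\kappa,\qquad\text{where}\quad h(u)=A_vA_u^{T} .
\]
The map $u\mapsto v$ has degree $4$, transposition is a reflection of $SU(2)=S^3$, and degrees add under pointwise multiplication. So, $h\colon S^3\to SU(2)$ has degree $3$. Multiplying $u$ by $e^{i\tau}$ inserts the matrix $\mathrm{diag}(e^{3i\tau},e^{-3i\tau})$ between $A_v$ and $A_u^T$. Hence, \emph{$h$ induces a map $Y\to SU(2)$ of degree $1$}.

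In order to replace $Y$ with a sphere, we extend the family over $K=Y\cup B^2$. The 2--cell is attached along the generator of $\pi_1(Y)$ given by $u=e^{i\tau}(1,1)/\sqrt2$, with $0\le\tau\le2\pi/3$. Along this loop we can keep $u=(1,1)/\sqrt2$ fixed and replace $t$ by $s=te^{-6i\tau}$. Since $q$ is regular at this point, we have $c=b-\beta a+\cdots$ with $\beta\ne0$. Then, for $\varepsilon$ small, two of the four branching points of $C_{u,s}\to X$ are close to the critical values $0$ and $\infty$ of $q$, and the other two are $b=\pm2\sqrt{\beta s}+O(s)$. We contract this loop of coverings of $B^3$ in three steps.

First, by linear interpolation at each level, we move the four points to $0$, $\infty$ and $b=\pm2\sqrt{\beta s}$. They remain distinct for $t>0$, so this is an isotopy of labelled branching sets. After it, the last two points turn rigidly around $v$, making one full turn along the loop.

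Second, we get rid of the cone point. A circle in $X\times\{\varepsilon\}$ which encloses the last two points has trivial monodromy, since it can be moved to the level $t=-1$, where it bounds an unbranched disk. So, the covering of $X\times\{\varepsilon\}$ extends over the inner ball with two straight chords as its branching set, one joining $0$ to $\infty$ and one joining the other two points. The covering space is a tree of four balls glued along three disks, hence a ball. We pass from the cone to this extension by the Alexander trick, inserting a copy of it in a concentric ball whose radius grows from zero.

Now the branching set consists of a fixed diameter and of a closed plane curve, which turns once around the radius through $v$ while staying away from the diameter. As a third step, we shrink this curve in its plane to a small round circle centered on that radius. Such a circle is determined by a unit normal vector, and this vector describes a loop in $S^2$. A contraction of this loop completes the extension of the family over $K$.

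The polyhedron $K$ is simply connected. This has two consequences. The clutching map, composed with $\kappa$, lifts up to homotopy to a map $K\to SU(2)$ which has degree $1$ on $Y$. Moreover, the Hurewicz homomorphism $\pi_3(K)\to H_3(K)$ is onto, so there is a semialgebraic map $\varphi\colon S^3\to K$ with $\varphi_*[S^3]=[Y]$. The clutching map of the pullback family under $\varphi$ generates $\pi_3(SO(3))$, and \eqref{closed} becomes a 3--fold branched covering $\CP^3\to S^6$.

For generic $\varepsilon$ and $\varphi$ this covering is simple. To see this, fix $u$. For small complex $t\ne0$, all the critical points of $C_{u,t}\to X$ are simple. This follows from the above expansion of $c$ if $q$ is regular at $u$, while in the remaining cases the projection has the form $\zeta=z^2+s/z$. The condition is algebraic in $t$, so it fails for at most finitely many values. Hence, for generic $\varepsilon$, a slice $B^3$ contains only finitely many points with a single counterimage, except when $u$ belongs to a subset of $Y$ of dimension at most two, disjoint from the attaching loop. In the exceptional slices such points form a graph. So, for $\varphi$ in general position, they form a subset of $S^6$ of dimension at most three, and no meridian has a 3--cycle as its monodromy.

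Finally, the covering is full. In fact, the image of $\varphi$ contains the whole open 2--cell: otherwise $\varphi$ could be deformed into $Y$, whereas every map $S^3\to Y$ has degree divisible by $3$. Thus, over some open subset of $S^3$, the slices are branched along a diameter and a small round circle. The flat disk bounded by one of these circles is a membrane. The sphere over it separates $X'$ from $X''$ in the corresponding copy of $S^2\times[0,1]$. So, it is homologous to a fiber of $\CP^3\to S^4$, which generates $H_2(\CP^3)$.

\section{Realization of the invariants}

Let $M$ be any closed simply connected 6--manifold. We complete the proof of the theorem by showing that $M\in\F$.

We may assume that $H_3(M)=0$. Indeed, every class $\gamma\in H_3(M)$ is spherical, and by the Whitney trick it is represented by an embedded 3--sphere. The normal bundle is trivial, since $\pi_2(SO(3))=0$. Surgery on this sphere preserves simple connectivity and replaces $H_3(M)$ by $\gamma^\perp/\langle\gamma\rangle$, where $\perp$ refers to the intersection form. If $\gamma$ has infinite order, the rank decreases. If $\gamma\ne0$ has finite order, the rank is unchanged and the order of the torsion subgroup decreases. After finitely many steps $H_3$ vanishes, and $M$ is recovered by the dual surgeries, which are on 2--spheres and hence preserve $\F$.

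When $H_3(M)=0$, the group $H=H_2(M)$ is free and $H^2(M)$ is its dual. Let $w\colon H\to\Z_2$ be the second Stiefel--Whitney class, let $\mu(x,y,z)=\langle xyz,[M]\rangle$ be the trilinear form on $H^2(M)$, and let $\pi\in H$ be the Poincar\'e dual of $p_1(M)$. By the classification theorem of Wall \cite{W} and Jupp \cite{J}, the isomorphism class of $(H,w,\mu,\pi)$ determines $M$ up to diffeomorphism among the closed simply connected 6--manifolds with $H_3=0$. For all $x,y\in H^2(M)$ and every integral lift $\xi$ of $w$, the Wu formula and the index theorem give (cf~\cite{J})
\begin{align}
\mu(x,x,y)+\mu(x,y,y)&\equiv\mu(x,y,\xi)\pmod 2,\label{wu}\\
\mu(\xi,\xi,\xi)&\equiv\xi(\pi)\pmod{48}.\label{index}
\end{align}

Keep $H$ and $w$ fixed. Consider the manifolds $Z\in\F$ with $H_3(Z)=0$, endowed with a homomorphism $f\colon H_2(Z)\to H$ such that $w\circ f=w_2(Z)$. Each of them determines a pair $(f_*\mu_Z,f(\pi_Z))$, consisting of a symmetric trilinear form on $H^2(M)$ and an element of $H$. By Section 2 these pairs form a group $G$, and they all satisfy \eqref{wu} and \eqref{index}. By Section 3, whenever $a,b\in H$ satisfy $w(a)=0$ and $w(b)=1$, the group $G$ contains the pairs
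\[
(a^3,4a)\qquad\text{and}\qquad(a\cdot b^2,3a),
\]
coming from $\CP^3$ and $S^2\times\CP^2$ respectively. Here
\begin{align*}
a^3(x,y,z)&=x(a)\,y(a)\,z(a),\\
(a\cdot b^2)(x,y,z)&=x(a)\,y(b)\,z(b)+x(b)\,y(a)\,z(b)+x(b)\,y(b)\,z(a).
\end{align*}
We show that $(\mu,\pi)\in G$, by subtracting elements of $G$ until nothing is left. The two congruences are preserved at each step.

Choose a basis of $H$ consisting of elements $e_1,\dots,e_r$ on which $w$ vanishes and, if $w\ne0$, of one more element $e_0$. Denote by $x_i$ the dual basis and put $\mu_{ijk}=\mu(x_i,x_j,x_k)$. In \eqref{wu} we take $\xi=x_0$ if $w\neq0$, and $\xi=0$ otherwise.

Suppose that $w\ne0$. Among the coefficients involving the index $0$, each of the following forms has only the indicated one different from zero (here $1\le i<j$):
\[
\begin{array}{ll}
(2e_0)^3-(2e_0)\cdot e_0^2 &\qquad \mu_{000}=2,\\[2pt]
e_i\cdot e_0^2 &\qquad \mu_{00i}=1,\\[2pt]
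e_i\cdot(e_0+e_i)^2-e_i\cdot e_0^2 &\qquad \mu_{0ii}=2,\\[2pt]
e_i\cdot(e_0+e_j)^2-e_i\cdot e_0^2 &\qquad \mu_{0ij}=1 .
\end{array}
\]
By \eqref{wu} with $x=y$, the coefficients $\mu_{000}$ and $\mu_{0ii}$ of $\mu$ are even. So, we can cancel all the coefficients involving the index $0$.

From now on $w$ is arbitrary. We cancel the coefficients with three distinct indices by using the forms $(e_i+e_j+e_k)^3$. Next, \eqref{wu} says that $\mu_{iij}\equiv\mu_{ijj}\pmod2$. These two coefficients are $(1,1)$ for the form $(e_i+e_j)^3$ and $(-1,1)$ for $(e_i-e_j)^3$, hence we can cancel both of them. The coefficients $\mu_{iii}$ are then cancelled by the forms $e_i^3$.

We are left with a pair $(0,\pi')$. By \eqref{index}, $\xi(\pi')$ is divisible by $48$ for every integral lift $\xi$ of $w$. Comparing $\xi$ with $\xi+2x$, we get $\pi'=24a$ for some $a\in H$. Moreover $\xi(a)$ is even, that is $w(a)=0$. Then
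\[
(0,\pi')=8\,(a^3,4a)-\big((2a)^3,8a\big)\in G .
\]

Thus, $(\mu,\pi)$ is realized by some $(Z,f)$. We can make $f$ surjective without changing the pair. For each $i\ge1$ we add a summand $\CP^3\#(-\CP^3)$ with both generators sent to $e_i$, and if $w\ne0$ we add a summand $S^2\times\CP^2$ with $a=0$ and $b=e_0$.

The kernel of $f$ is now a direct summand of $H_2(Z)$ on which $w_2$ vanishes. Surgery on a basis of it gives a manifold $Z'\in\F$. Each surgery is on a primitive class, so $H_3(Z')=0$, and $f$ induces an isomorphism $H_2(Z')\cong H$ which preserves $w_2$. The classes $f^*x$, with $x\in H^2(M)$, extend over the trace of the surgeries. Therefore their triple products and their products with $p_1$ have the same values on $Z'$ as on $Z$. It follows that $Z'$ has invariants $(H,w,\mu,\pi)$, and so $M\cong Z'\in\F$.

\section{Final remarks}

Together with the bound of \cite{BE}, the theorem shows that the least degree of a branched covering $M\to S^6$ is exactly three for every closed simply connected $M$ with $\mu\ne0$. This includes all the symplectic ones, and in particular all the simply connected smooth projective threefolds. The same bound shows that the theorem fails without simple connectivity, because of $T^6$, and that it fails in dimension eight, because of $\CP^4$.

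The singularities of the branching set cannot be avoided. Suppose that $p\colon M\to S^6$ is a 3--fold covering, simple or not, branched over a smooth submanifold. Let $R_k\subset M$ be the submanifold where the local degree is $k$, and let $\epsilon_k$ be its twisted normal Euler class. The Riemann--Hurwitz formula for $p_1$ (cf~\cite{B}) gives, for every $x\in H^2(M)$,
\[
\langle p_1(M)\,x,[M]\rangle=-3\,\langle \epsilon_2\,x,[R_2]\rangle-8\,\langle \epsilon_3\,x,[R_3]\rangle .
\]
Each point of $R_3$ is a whole fiber of $p$. So, on $R_3$ the class $3x$ is the pullback of the transfer of $x$, which lies in $H^2(S^6)=0$. Hence, the last term vanishes and the left hand side is divisible by $3$. For $\CP^3$ it equals $4$ when $x$ is the hyperplane class.

Our argument uses general position for membranes and the classification of 6--manifolds. Neither is available in dimension four, so it gives no information on the question of \cite{BCKM}. In higher dimensions, a simply connected $m$--manifold has cup length at most $\lfloor m/2\rfloor$, and the theorem is the first case of the following problem.

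\begin{question}
For $m\ge6$, is every closed simply connected PL $m$--manifold a branched cover of $S^m$ with at most $\lfloor m/2\rfloor$ sheets?
\end{question}

\end{document}
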